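\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,a4wide,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\bW}{\mathbf W}
\newcommand{\bb}{\mathbf b}
\newcommand{\one}{\mathbf 1}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\fp}{\operatorname{f.p.}\!\int}
\begin{document}
\title[Inelasticity of pure multi-solitons]{Inelasticity of pure multi-solitons for the 5D energy critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study the solutions of the focusing energy critical wave equation in 5D that converge in the energy space, as $t\to+\infty$, to a sum of $K\ge2$ traveling ground states with distinct speeds. No rate of convergence is assumed. We prove that every such solution radiates as $t\to-\infty$ in two cases: when $K=2$, including the dipole left open by Martel and Merle, and when the speeds are not collinear, for any $K$ and any signs, scales and translations. For $K\ge3$ collinear speeds we still need the non-cancellation condition of Martel and Merle. We also prove that the convergence always has rate $t^{-1}$, which removes the decay hypothesis from their classification of multi-solitons.
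\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
This paper concerns collisions of solitons for the equation
\begin{equation}\label{wave}
\Box u=f(u),\qquad \Box=\partial_t^2-\Delta,\quad f(u)=|u|^{\frac43}u,\quad (t,x)\in\R\times\R^5.
\end{equation}
Solutions are continuous in $\dot H^1\times L^2$ and have locally finite Strichartz norms, as in \cite{KM}. Let $W(x)=(1+|x|^2/15)^{-3/2}$ be the ground state. For $|\bl|<1$, let $W_{\bl}$ be $W$ contracted by the factor $(1-|\bl|^2)^{1/2}$ in the direction of $\bl$. Fix $K\ge2$, signs $\epsilon_k$, scales $\lambda_k>0$, points $\mathbf y_k\in\R^5$ and distinct speeds $\bl_k\in\R^5$ with $|\bl_k|<1$. The functions
\[
W_k(t,x)=\epsilon_k\lambda_k^{-\frac32}W_{\bl_k}\Big(\frac{x-\bl_kt-\mathbf y_k}{\lambda_k}\Big),\qquad 1\le k\le K,
\]
solve \eqref{wave}. A \emph{pure multi-soliton} is a solution $u$ on some interval $[T_0,+\infty)$ such that
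\begin{equation}\label{pure}
\lim_{t\to+\infty}\Big\|\nabla_{t,x}\Big(u-\sum_kW_k\Big)(t)\Big\|_{L^2}=0 .
\end{equation}
Such solutions exist for all values of the parameters \cite{MM3}; see \cite{MM1,Yu} for earlier cases. They need not be global. However, by small data theory and finite speed of propagation, they extend uniquely to the region $t+|x|>A$ for $A$ large \cite{MM2}. So one can ask whether they carry energy in this region as $t\to-\infty$.

Martel and Merle \cite{MM2} gave the first answer, for $K=2$, and extended it to all $K$ in \cite{MM3}. Set
\[
\gamma_k=(1-|\bl_k|^2)^{-\frac12},\qquad c_{jk}=\gamma_j\gamma_k(1-\bl_j\cdot\bl_k),\qquad
\Psi=\sum_k\sum_{j\ne k}\frac{\lambda_k\,\epsilon_j\lambda_j^{3/2}}{(c_{jk}^2-1)^{3/2}} .
\]
They prove that if $\Psi\neq0$, the particular multi-soliton that they construct satisfies \eqref{five} below. For $K=2$, the excluded case $\Psi=0$ is the \emph{dipole} $\epsilon_1=-\epsilon_2$, $\lambda_1=\lambda_2$. In \cite{MM4}, for collinear speeds, they classify the solutions for which the norm in \eqref{pure} is $O(t^{-1/2-\delta})$ and deduce inelasticity results for that class. They leave open the classification under \eqref{pure} alone.

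We remove the condition on $\Psi$ for two solitons and for all non-collinear speeds, and we treat every pure multi-soliton.

\begin{theorem}\label{th1}
Let $u$ be any pure multi-soliton.
\begin{enumerate}[label=\emph{(\roman*)}]
\item Assume that $K=2$, or that the points $\bl_1,\dots,\bl_K$ do not all lie on a line. Then there is $C>0$ such that, for all large $A$,
\begin{equation}\label{seven}
\liminf_{t\to-\infty}\|\nabla u(t)\|_{L^2(|x|>|t|+A)}\ge CA^{-\frac72}.
\end{equation}
\item For any speeds, if $\Psi\ne0$, then there is $C>0$ such that, for all large $A$,
\begin{equation}\label{five}
\liminf_{t\to-\infty}\|\nabla u(t)\|_{L^2(|x|>|t|+A)}\ge CA^{-\frac52}.
\end{equation}
\end{enumerate}
\end{theorem}

In both cases $u$ cannot converge to a sum of solitons as $t\to-\infty$, whatever their number and parameters. In particular, \emph{no collision of two solitons is elastic}. For radial multi-bubbles, the absence of elastic collisions is known and is closely tied to soliton resolution \cite{DKM3,JL}.

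The proof also gives the following rate.

\begin{theorem}\label{th2}
Every pure multi-soliton satisfies $\|\nabla_{t,x}(u-\sum_kW_k)(t)\|_{L^2}\lesssim t^{-1}$ for large $t$.
\end{theorem}

When all the $\bl_k$ are parallel to one vector, Theorems 2 and 3 of \cite{MM4} provide a family $\{S_{\mathbf A}\}_{\mathbf A\in\R^K}$ of pure multi-solitons containing every solution for which the norm in \eqref{pure} is $O(t^{-1/2-\delta})$ for some $\delta>0$. Theorem \ref{th2} therefore answers the question of \cite{MM4}.

\begin{corollary}
If all the $\bl_k$ are parallel to one vector, the pure multi-solitons are exactly the solutions $S_{\mathbf A}$.
\end{corollary}

One case remains open: $K\ge3$, all the speeds on a line, and $\Psi=0$ (which requires solitons of both signs). We also do not prove that the exponent $\frac72$ is optimal when $\Psi=0$.

\subsection{Outline of the proof}
In Section \ref{S3} we show that any pure multi-soliton is within $O(t^{-5/2})$ of a sum of free fields generated by modulated solitons. We use Strichartz and local decay estimates instead of an energy functional. This is in the spirit of the work of Chen \cite{Ch} on moving potentials, and of Chen and Jendrej \cite{CJ}, who classify Klein--Gordon multi-solitons without assuming a rate. The modulation parameters obey a feedback law that moves the kernel of the linearized operator to the eigenvalue $-1$.

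As in \cite{MM2}, we detect radiation outside light cones, following the channels of energy of \cite{DKM1}. We do so by pairing $u$ with free waves dilated by a factor $A$. If these waves vanish on the trajectories of the solitons, the main term is $A^{-1}\int f(\varphi)\zeta$, where $\varphi$ is the sum of the tails of the solitons. This is the content of Section \ref{S5}.

Section \ref{S4} proves that this term is not always zero. Since $\varphi$ may change sign, no positivity is available. We write the term as a period integral and show that its analytic continuation has a square root singularity. The use of monodromy for such questions goes back to the work of Arnold and Vassiliev on potentials and volumes; see \cite{Va}. The complex zero set of $\varphi$ is out of our control. It only multiplies $\varphi^{7/3}$ by cube roots of unity, however, so it disappears modulo $1-e^{2i\pi/3}$. This reduces the problem to an explicit elliptic integral.

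\subsection{Notation}
We write $X=(t,x)$, $|X|=|t|+|x|$ and $X\cdot X'=-tt'+x\cdot x'$. All dot products are extended bilinearly to complex vectors. Let $U_k=\gamma_k(1,\bl_k)$ and
\[
\mathcal R_k(X)=X\cdot X+(X\cdot U_k)^2,\quad \rho_k=\mathcal R_k^{1/2},\quad q_k=15^{\frac32}\epsilon_k\lambda_k^{\frac32},\quad \varphi=\sum_kq_k\rho_k^{-3}.
\]
Let $(\tau_k,x_k)$ be inertial coordinates in which $W_k=Q_k(x_k)$ is static and centered at $0$, with $t=\gamma_k\tau_k$ on $\{x_k=0\}$. Set $r_k=|x_k|$ and $V_k=f'(Q_k)$. We drop the index $k$ when only one soliton is involved.

Let $\mathcal C_k=\{r_k\le\sigma_0t\}$, with $\sigma_0>0$ small. For large $t$ these cones are disjoint, $\gamma_k\tau_k\ge t/2$ on $\mathcal C_k$, and $r_k\gtrsim|X|$ outside $\mathcal C_k$. Where $t+|x|$ is large, $\tau_k+r_k\gtrsim t+|x|$. For a time interval $I$, set
\[
\|\varepsilon\|_{\mathcal S(I)}=\|\varepsilon\|_{L^2(I;L^5)}+\sup_I\|\nabla_{t,x}\varepsilon\|_{L^2},\qquad
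\|F\|_{\mathcal N(I)}=\inf\Big(\|F_0\|_{L^1(I;L^2)}+\sum_k\|\jp{r_k}F_k\|_{L^2(I\times\R^5)}\Big),
\]
the infimum being over $F=F_0+\sum_kF_k$. By interpolation, the $\mathcal S$ norm controls the $L^{7/3}L^{14/3}$ norm.

\section{Preliminaries}
\subsection{The linear wave equation}
Let $GF$ be the advanced solution of $\Box GF=F$. In any inertial frame, Kirchhoff's formula and a radial integration by parts give
\begin{equation}\label{kir}
8\pi^2GF(t,x)=\int\Big(\frac F{|y|^3}-\frac{\partial_tF}{|y|^2}\Big)(t+|y|,x+y)\,dy
=\int\frac{3F+y\cdot\nabla F}{|y|^3}(t+|y|,x+y)\,dy .
\end{equation}
By the second formula and Minkowski's inequality, if $|F|+\jp x|\nabla F|\le m(t)\jp x^{-3}$, then
\begin{equation}\label{tail}
\|GF(\cdot,x)\|_{L^2(\sigma,\infty)}\lesssim\jp x^{-1}\|m\|_{L^2(\sigma,\infty)}\qquad\text{for all }\sigma.
\end{equation}

\begin{lemma}\label{lfree}
\emph{(i)} $\|GF\|_{\mathcal S([T,\infty))}\lesssim\|F\|_{\mathcal N([T,\infty))}$.

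\emph{(ii)} Fix $R\geq1$ and $j\ne k$. If $F$ is supported in $\{r_j\le R\}$, then
\[
\|GF\|_{L^2(r_k\le R,\,t\ge T)}\le o(1)\|F\|_{L^2(t\ge T)}\quad\text{as }T\to\infty,\text{ uniformly in }F.
\]
\end{lemma}
\begin{proof}
For $F\in L^1L^2$, (i) is the endpoint Strichartz estimate \cite{KT}. Let $F$ be supported in $\{r_j\le R\}$, and put $F_n=\one_{nR\le t<(n+1)R}F$. Then $\|GF_n\|_{\mathcal S}\lesssim R^{1/2}\|F_n\|_{L^2}$. The boundary of a forward light cone meets $\{r_j\le R\}$ during a time $O(R)$. By the strong Huygens principle, the supports of the $GF_n$ therefore have bounded overlap. Hence $\|GF\|_{\mathcal S}\lesssim R^{1/2}\|F\|_{L^2}$, and (i) follows by summing over dyadic $R$.

For (ii), the support of $GF_n$ meets $\{r_k\le R,\ t\ge T\}$ only during a time $O(R)$, which precedes $nR$ by at least $cT$. There $GF_n$ is a free wave. Its data at time $nR$ are supported in a ball of radius $O(R)$ and are $O(\|F_n\|_{L^2})$ in $\dot H^1\times L^2$. After translation and normalization, such data form a relatively compact subset of $L^2\times\dot H^{-1}$. So their local $L^2$ norms disperse uniformly. We conclude by bounded overlap.
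\end{proof}

A \emph{test wave} is a function
\[
\zeta(t,x)=\int_{\mathbb S^4}g(t-\omega\cdot x,\omega)\,d\omega,\qquad g\in C_c^\infty((0,\infty)\times\mathbb S^4),\qquad\int g\,ds=\int sg\,ds=0 .
\]
This class is invariant under dilations and Lorentz transformations. A test wave is a smooth solution of $\Box\zeta=0$ with bounded derivatives. It is supported in some set $\{t+|x|\ge c,\ t-|x|\le C\}$ with $c>0$, and its integral along any timelike line is zero. Moreover $\partial_t\zeta=-\operatorname{div}\boldsymbol\zeta$, where $\boldsymbol\zeta=\int\omega\, g(t-\omega\cdot x,\omega)d\omega$. Both $\zeta$ and $\boldsymbol\zeta$ lie in $L^\infty L^2$: their spatial Fourier transforms decay rapidly, and are $O(|\xi|^{-2})$ at $0$ by the moment conditions.

\subsection{The linearized operator}
We work in the rest frame of one soliton $Q$. The kernel of $-\Delta-V$ in $\dot H^1$ is the tangent space to the six-parameter family of translates and dilates of $Q$ \cite{Re}. Choose $\tilde Z\in C_c^\infty(\R^5;\R^6)$ whose pairing with this kernel is non-degenerate. By the inverse function theorem, the family can be parametrized near $Q$ as $Q_p$, $p\in\R^6$ small, so that
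\begin{equation}\label{param}
(Q_p-Q,\tilde Z)=p .
\end{equation}
Then $Z=\partial_pQ_p|_{p=0}$ is a basis of the kernel, dual to $\tilde Z$. Also $|\partial_p^\alpha\partial_x^\beta Q_p|\lesssim\jp x^{-3-|\beta|}$. Set
\[
\mathcal H=L^2(\R^5,V\,dx),\qquad \mathcal K_R\psi=\one_{r\le R}\,G\big[\one_{r\le R}V\psi+(\psi,\tilde Z)\cdot Z\big].
\]

\begin{lemma}\label{lBS}
There is $C>0$ with the following property. For all large $R$ and all $\theta>0$, there is $L>0$ such that, if $\psi\in L^2((\sigma,\infty);\mathcal H)$ is supported in $\{r\le R\}$ and $\psi=\mathcal K_R\psi+h$ for $\tau>\sigma$, then
\[
\|\psi\|_{L^2((\sigma+L,\infty);\mathcal H)}\le C\|h\|_{L^2((\sigma,\infty);\mathcal H)}+\theta\|\psi\|_{L^2((\sigma,\infty);\mathcal H)} .
\]
\end{lemma}
\begin{proof}
Under the Fourier transform in $\tau$, $G$ becomes a boundary value $G(z)$ of $(-\Delta-z^2)^{-1}$, $z\in\R$. Let $\mathcal K(z)\psi=G(z)[V\psi+(\psi,\tilde Z)\cdot Z]$. This operator is compact on $\mathcal H$, is norm continuous in $z$, and tends to $0$ as $|z|\to\infty$. For the first term this is the limiting absorption principle \cite{Ag,Je}, since $V\simeq\jp x^{-4}$. For the second it follows from \eqref{kir}, dominated convergence and the Riemann--Lebesgue lemma, since $\jp x^{-1}\in\mathcal H$.

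Suppose that $\psi=\mathcal K(z)\psi$, and let $c=(\psi,\tilde Z)$.

If $z\ne0$, then $z^2G(z)Z=G(z)VZ-Z$, so $\tilde\psi=\psi+z^{-2}c\cdot Z$ satisfies $\tilde\psi=G(z)V\tilde\psi$. There are no positive eigenvalues or resonances \cite{Ag}, so $\tilde\psi=0$. Pairing with $\tilde Z$ gives $(1+z^{-2})c=0$. Hence $\psi=0$.

If $z=0$, then $(-\Delta-V)\psi=c\cdot Z$, and $\psi$ is the sum of an $\dot H^1$ function and of $c\cdot G(0)Z$. The latter is $O(\jp x^{-1})$ with gradient $O(\jp x^{-2})$. Pairing with $Z\in L^2$ gives $c=0$. So $\psi$ lies in the kernel and is orthogonal to $\tilde Z$. Hence $\psi=0$.

Thus $(I-\mathcal K(z))^{-1}$ is uniformly bounded. By compactness, $\one_{r\le R}\mathcal K(z)\one_{r\le R}\to\mathcal K(z)$ uniformly in $z$. So $M_R=(I-\mathcal K_R)^{-1}$ is bounded on $L^2(\R;\mathcal H)$, uniformly for large $R$. Its symbol is uniformly continuous, hence a uniform limit of symbols whose kernels have compact support in $\tau$. Therefore $\|\one_{\tau>\sigma+L}M_R\one_{\tau<\sigma}\|\to0$ as $L\to\infty$.

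Extend $\psi$ by $0$ for $\tau<\sigma$. Since $G$ is advanced, $(I-\mathcal K_R)\psi=\one_{\tau>\sigma}h-\one_{\tau<\sigma}\mathcal K_R\psi$. Applying $M_R$ gives the result.
\end{proof}

\section{Asymptotics of an arbitrary pure multi-soliton}\label{S3}
\subsection{The field of a modulated soliton}
Given a small function $p_k\in W^{2,\infty}(\R;\R^6)$, set
\[
P_k=Q_{k,p_k(\tau_k)}(x_k),\qquad \bW_k=W_k+G[f(P_k)-f(W_k)],\qquad Y_k=\bW_k-P_k .
\]
Then $\Box\bW_k=f(P_k)$. Since $\Box P_k=f(P_k)+\partial_\tau^2P_k$, we also have $Y_k=-G[\partial_\tau^2P_k]$.

\begin{lemma}\label{lY}
Assume $|p|+|p'|\le\mu\ll1$. With all norms taken on $\tau>\sigma$, in the rest frame,
\begin{gather}
\|Y(\cdot,x)\|_{L^2}\lesssim\jp x^{-1}\|p''\|_{L^2},\qquad\|(Y+G[p''\cdot Z])(\cdot,x)\|_{L^2}\lesssim\mu\jp x^{-1}\|p''\|_{L^2},\label{Y1}\\
\big\||Y(\cdot,x)|^{\frac73}\big\|_{L^2}\lesssim\mu\jp x^{-\frac{14}3}\|p''\|_{L^2}.\label{Y2}
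\end{gather}
Moreover, if $s=\tau+|x|\ge1$, then
\begin{equation}\label{Y3}
|\bW-Q|\lesssim\jp x^{-3}\sup_{[s/2,\infty)}|p|+\jp x^{-2}\Big(\sup_{[s/2,\infty)}|p'|+s^{-2}\Big).
\end{equation}
\end{lemma}
\begin{proof}
The Gagliardo--Nirenberg inequality on a half-line gives $\|p'\|_{L^4}^2\lesssim\mu\|p''\|_{L^2}$. The function $\partial_\tau^2P-p''\cdot Z$ satisfies the hypothesis of \eqref{tail} with $m=C(\mu|p''|+|p'|^2)$. This proves \eqref{Y1}.

Next, $P(\tau,\cdot)=(-\Delta)^{-1}f(P(\tau,\cdot))$ and $|\partial_\tau f(P)|\lesssim|p'|\jp x^{-7}$. Subtracting this identity from the first formula in \eqref{kir} gives
\[
\|Y(\cdot,x)\|_{L^{14/3}}\lesssim\|p'\|_{L^{14/3}}\int\jp{x+y}^{-7}|y|^{-2}dy\lesssim\jp x^{-2}\|p'\|_{L^{14/3}},
\]
and \eqref{Y2} follows.

For \eqref{Y3}, use the same formula. Where $|x+y|\le s/2$, we have $\tau+|y|\ge s/2$. The region $|x+y|>s/2$ contributes $O(s^{-2}\jp x^{-2})$.
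\end{proof}

\subsection{Decay estimates}
\begin{proposition}\label{pdec}
Let $u$ be a pure multi-soliton. There exist small functions $p_k$ such that $\varepsilon=u-\sum_k\bW_k$ satisfies, for $T$ and $\tau$ large,
\begin{equation}\label{dec}
\|\varepsilon\|_{\mathcal S([T,\infty))}+\sum_k\|p_k''\|_{L^2(\gamma_k\tau>T)}\lesssim T^{-\frac52},\qquad|p_k(\tau)|+\tau|p_k'(\tau)|\lesssim\tau^{-1}.
\end{equation}
Consequently, where $t+|x|$ is large,
\begin{equation}\label{far}
|\bW_k-W_k|\lesssim\jp{r_k}^{-3}(t+|x|)^{-1}+\jp{r_k}^{-2}(t+|x|)^{-2}.
\end{equation}
\end{proposition}
\begin{proof}
We choose, in this order, $\theta$ small, then $R$, $L$ and $T_1$ large. Implicit constants do not depend on these choices. Let $\tilde u=u-\sum W_k$ and
\[
\mu=T_1^{-1}+\sup_{t\ge T_1/2}\|\nabla_{t,x}\tilde u(t)\|_{L^2},
\]
so that $\mu\to0$ as $T_1\to\infty$.

\textbf{Modulation.} Let $\pi_k(\tau)=\int\tilde u(\tau,x_k)\tilde Z_k\,dx_k$. By the trace theorem, $\pi_k(\tau)\to0$ as $\tau\to\infty$, and $|\pi_k|\lesssim\mu$ for $\gamma_k\tau\ge T_1$. For $T_2\in[T_1,\infty]$, define
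\[
p_k=\tfrac12e^{-|\cdot|}*\big(\one_{T_1\le\gamma_k\tau\le T_2}\pi_k\big).
\]
Then $|p_k|+|p_k'|+|p_k''|\lesssim\mu$, and $p_k''=p_k-\pi_k$ for $T_1<\gamma_k\tau<T_2$. Assume for now that $T_2<\infty$. Set
\[
N(T)=\|\varepsilon\|_{\mathcal S([T,\infty)\cap[T_1,T_2])}+\sum_k\|p_k''\|_{L^2(\gamma_k\tau>T)},\qquad
\delta(T)=\max_k\sup_{\gamma_k\tau>T}|p_k'| .
\]
Put $\mathcal B(T)=T^{-5/2}+\delta(cT)T^{-7/6}$, for a small fixed $c>0$. We write $\beta$ for any quantity that is at most $C_R\,\mu$ and tends to $0$ as $T_2\to\infty$.

By Lemma \ref{lfree},
\[
\|\nabla_{t,x}(\bW_k-W_k)(T_2)\|_{L^2}^2\lesssim\int|p_k|^2\jp{(T_2-\gamma_k\tau)_+}^{-7}d\tau .
\]
Hence $\|\nabla_{t,x}\varepsilon(T_2)\|_{L^2}\le\beta$. For $T_1\le t\le T_2$, we have
\begin{equation}\label{duh}
\varepsilon=\varepsilon_L+G[\one_{t\le T_2}\mathcal F],\qquad\mathcal F=f(u)-\sum_kf(P_k),
\end{equation}
where $\varepsilon_L$ is a free wave with $\|\varepsilon_L\|_{\mathcal S}\le\beta$.

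\textbf{The source term.} Let $T\ge T_1$ and $t\geq T$. By \eqref{Y3},
\[
|\bW_j|\lesssim\jp{r_j}^{-3}+\delta(cT)\jp{r_j}^{-2}.
\]
Outside the cones, $|\mathcal F|\lesssim|\varepsilon|^{7/3}+|X|^{-7}+\delta(cT)|X|^{-14/3}$. In $\mathcal C_k$, write
\[
u=P_k+\psi_k+E_k,\qquad\psi_k=\varepsilon+Y_k,\qquad E_k=\sum_{j\ne k}\bW_j=O\big(t^{-3}+\delta(cT)t^{-2}\big).
\]
Taylor's formula and the inequality $\jp r^{-1}a^2\le\theta\jp r^{-4}|a|+C_\theta|a|^{7/3}$ give
\[
|\mathcal F-V_k\psi_k|\lesssim(\theta+\mu)\jp{r_k}^{-4}|\psi_k|+\jp{r_k}^{-4}|E_k|+C_\theta\big(|\varepsilon|^{\frac73}+|Y_k|^{\frac73}+|E_k|^{\frac73}\big)+t^{-7}.
\]
We measure the terms with $\jp{r_k}^{-4}$ and the term $|Y_k|^{7/3}$ in the weighted $L^2$ norm, using H\"older's inequality, \eqref{Y1} and \eqref{Y2}. We measure the other terms in $L^1L^2$. It follows that $\mathcal F_0=\mathcal F-\sum_k\one_{r_k\le R}V_k\psi_k$ satisfies $\|\mathcal F_0\|_{\mathcal N([T,T_2])}\lesssim\mathcal E(T)$, where
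\[
\mathcal E(T)=(\theta+R^{-1})N(T/2)+C_\theta\big(\mu N(T/2)+N(T)^{\frac73}+\mathcal B(T)\big)+\beta .
\]

\textbf{The local norms.} From now on, replace $\psi_k$ and $\mathcal F_0$ by $0$ for $t>T_2$. Let
\[
n(T)=\sum_k\|V_k^{1/2}\psi_k\|_{L^2(r_k\le R,\ t\ge T)} .
\]
By \eqref{Y1}, $n(T)\lesssim N(T/2)$. By \eqref{param}, away from the two endpoints,
\[
\pi_k-p_k=\Big(\psi_k+\sum_{j\ne k}(\bW_j-W_j),\tilde Z_k\Big).
\]
Therefore, with $C$ depending only on the support of $\tilde Z_k$,
\begin{equation}\label{feed}
\|p_k''+(\psi_k,\tilde Z_k)\|_{L^2(\gamma_k\tau>T+C)}\lesssim\mathcal B(T)+\beta .
\end{equation}
Together with \eqref{duh} and Lemma \ref{lfree}(i), this yields
\begin{equation}\label{Nn}
\|\varepsilon\|_{\mathcal S([T,T_2])}+\sum_k\|p_k''\|_{L^2(\gamma_k\tau>T+C)}\lesssim n(T)+\mathcal E(T).
\end{equation}

On $\{r_k\le R,\ T\le t\le T_2\}$, equation \eqref{duh} reads $\psi_k=\mathcal K_R\psi_k+h_k$, with
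\[
h_k=\varepsilon_L+G\mathcal F_0+\sum_{j\ne k}G[\one_{r_j\le R}V_j\psi_j]+\big(Y_k+G[p_k''\cdot Z_k]\big)-G\big[\big(p_k''+(\psi_k,\tilde Z_k)\big)\cdot Z_k\big].
\]
For $t>T_2$, the same equation holds with $h_k=-\mathcal K_R\psi_k$. This part of $h_k$ has norm at most $\beta$, since it only involves $\psi_k$ within a time $O(R)$ of $T_2$.

We estimate the first two terms of $h_k$ by Lemma \ref{lfree}(i), the third by Lemma \ref{lfree}(ii), the fourth by \eqref{Y1}, and the last by \eqref{tail} and \eqref{feed}. On the tube, $t-\gamma_k\tau_k=O(R)$. So Lemma \ref{lBS} gives, for $L$ large and then $T_1$ large,
\begin{equation}\label{nN}
n(T+L)\lesssim\mathcal E(T)\qquad(T\ge T_1).
\end{equation}
We now fix the constants so that the resulting coefficient of $N(T/2)$, when \eqref{nN} is inserted in \eqref{Nn}, is at most $10^{-3}$.

\textbf{Uniform bound.} We have $n(T_1)\le n(T_1+L)+C_{R,L}\,\mu$ and $N(T_1/2)\le N(T_1)+C\mu$. So \eqref{Nn} and \eqref{nN} at $T=T_1$ give
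\[
N(T_1)\le C'\big(N(T_1)^{7/3}+\mu\big),
\]
with $C'$ independent of $T_1$ and $T_2$. The quantity $N(T_1)$ is continuous in $T_2$, and is $O(\mu)$ when $T_2=T_1$. For $T_1$ large, it follows that $N(T_1)\le2C'\mu$ for all $T_2$. In particular, the term $N(T)^{7/3}$ can be absorbed.

\textbf{Decay.} As $T_2\to\infty$, the functions $p_k$, $p_k'$, $p_k''$ converge uniformly to those defined with $T_2=\infty$. By lower semicontinuity, $\bar N(T)=\limsup_{T_2\to\infty}N(T)$ bounds the left-hand side of the first estimate in \eqref{dec}. It satisfies
\[
\bar N(T)\le\tfrac1{100}\bar N(T/4)+C\,\mathcal B(T/2)\qquad(T\ge4T_1).
\]
Hence $\mathcal B(T)\lesssim T^{-b}$ with $\frac12<b\le\frac52$ implies $\bar N(T)\lesssim T^{-b}$. Since $p_k'\to0$, this in turn implies $\delta(T)\lesssim T^{1/2-b}$. We start from $b=\frac76$ and obtain $b=\frac{11}6$, then $b=\frac52$. Since $p_k\to0$, this proves \eqref{dec}. Finally, \eqref{far} follows from \eqref{Y3}.
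\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $\tilde P_k=Q_{k,p_k(t/\gamma_k)}(x_k)$, so that $\|\nabla_{t,x}(\tilde P_k-W_k)(t)\|_{L^2}\lesssim t^{-1}$. By \eqref{dec},
\[
|\Box\tilde P_k-f(\tilde P_k)|\lesssim t^{-2}\jp{r_k}^{-4}+\big(|p_k''(t/\gamma_k)|+t^{-4}\big)\jp{r_k}^{-3}.
\]
Also, $|f(\tilde P_k)-f(P_k)|$ is $O(t^{-2}\jp{r_k}^{-6})$ in $\mathcal C_k$ and $O(|X|^{-7})$ outside. So $\Box(\tilde P_k-\bW_k)$ has $\mathcal N([T,\infty))$ norm $O(T^{-3/2})$. By Lemma \ref{lfree}, $\|\nabla_{t,x}(\tilde P_k-\bW_k)(t)\|_{L^2}\lesssim t^{-3/2}$. We conclude by \eqref{dec}.
\end{proof}

\section{Non-vanishing of the interaction of the tails}\label{S4}
\begin{proposition}\label{pnv}
Assume that some line contains exactly two of the points $\bl_k$. Then there is a test wave $\zeta$, vanishing to order three on every line $\R U_k$, such that $\int_{\R^6}f(\varphi)\zeta\ne0$.
\end{proposition}
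The integral converges absolutely, since $|f(\varphi)|\lesssim\sum\rho_k^{-7}$. The hypothesis holds if $K=2$. By the Sylvester--Gallai theorem, it also holds whenever the $\bl_k$ are not collinear.

After relabeling and a Lorentz transformation, we may assume that
\begin{equation}\label{ord}
U_1=(1,0),\qquad U_j=(c_j,\bb_j)\ \ (j\ge2),\qquad\bb_j\text{ is not parallel to }\bb_2\text{ for }j\ge3 .
\end{equation}
In this section we suppose that the conclusion of the proposition fails, and we derive a contradiction.

\subsection{A differential equation}
The function $F=f(\varphi)-\sum f(q_k\rho_k^{-3})$ is even, homogeneous of degree $-7$, and integrable on $\mathbb S^5$. For $\zeta$ as in the proposition, $\int\rho_k^{-7}\zeta=0$, as one sees by integrating along lines parallel to $U_k$. So $\int F\zeta=0$ for all such $\zeta$. For $n\in\R^6$ and $h\in C_c^\infty(0,\infty)$, polar coordinates give
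\begin{equation}\label{cos}
\int F(X)h(-n\cdot X)\,dX=H(n)\int h(s)s^{-2}ds,\qquad H(n)=\frac12\int_{\mathbb S^5}|n\cdot X|\,F(X).
\end{equation}

Parametrize null vectors by $n(\xi)=(1+\xi\cdot\xi,\,2\xi,\,1-\xi\cdot\xi)$, $\xi\in\C^4$. Fix $\xi'\in\C^4\setminus\{0\}$ with $\xi'\cdot\xi'=0$, and set $\partial=\xi'\cdot\nabla_\xi$ and $\eta=\partial n$. Then
\[
\partial\eta=0,\qquad\eta\cdot\eta=\eta\cdot n=0 .
\]
Let $s=-n\cdot X$ and $D_j=-n\cdot U_j$. The linear form $m_j(X)=D_j\partial s-s\,\partial D_j$ vanishes at $U_j$ and satisfies $\partial m_j=0$.

List each index three times in a row as $j_0,\dots,j_{3K-1}$, and define
\[
\mathcal Q(z)=\mathcal Q_{3K-1}\cdots\mathcal Q_0,\qquad\mathcal Q_l=D_{j_l}\partial-(z-l)(\partial D_{j_l}).
\]
By induction,
\[
\mathcal Q(\lambda\partial_\lambda)\,h(\lambda s)=\lambda^{3K}h^{(3K)}(\lambda s)\prod_jm_j^3 .
\]
Take $\chi\in C_c^\infty(\R^4)$, and take $h$ with two vanishing moments and $\int hs^{-2}\ne0$. The function
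\[
\zeta=\int_{\R^4}\chi\,h^{(3K)}(s)\prod_j m_j^3\,d\xi
\]
vanishes to order three on the lines $\R U_k$. After integrating by parts in $\xi$, it is a finite sum of terms $\int\chi_l\,((s\partial_s)^lh)(s)\,d\xi$. So its real and imaginary parts are test waves. By \eqref{cos}, $\int Fh(\lambda s)\,dX$ is homogeneous of degree $1$ in $\lambda$. We conclude that $\mathcal Q(1)H=0$ on $\R^4$, in the sense of distributions.

For $z=1$ we have $\mathcal Q_1\mathcal Q_0=D_{j_0}^2\partial^2$. Moreover,
\begin{equation}\label{T}
\mathcal T:=\partial^2H=\int_{\mathbb S^5\cap n^\perp}(\eta\cdot X)^2f(\varphi)\,\nu .
\end{equation}
Here $\nu$ is the contraction of $dX/d(n\cdot X)$ with the Euler vector field. The terms $f(q_k\rho_k^{-3})$ do not contribute, by rotation invariance in the frame of $U_k$ and because $\eta\cdot\eta=0$. Thus
\begin{equation}\label{ode}
\mathcal Q_{3K-1}\cdots\mathcal Q_2\,(D_{j_0}^2\mathcal T)=0,\qquad\mathcal Q_l=D_{j_l}^{2-l}\,\partial\,D_{j_l}^{l-1}.
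\end{equation}
This is an ordinary differential equation on each complex line $\xi+\C\xi'$. It is solved by successive integrations. Hence, \emph{near $D_1=0$, each of its solutions is a polynomial in $\log D_1$ with meromorphic coefficients.}

\subsection{Complex cycles}
For a complex null vector $n$, let $\mathcal X_n$ be the set of $(X,\rho_1,\dots,\rho_K,w)$ such that
\[
n\cdot X=0,\qquad\rho_j^2=\mathcal R_j(X)\ne0,\qquad w^3=\sum_jq_j\rho_j^{-3},
\]
modulo $(X,\rho,w)\sim(\lambda X,\lambda\rho,\lambda^{-1}w)$. It carries the two $4$-forms
\[
\Omega=(\eta\cdot X)^2w^7\nu,\qquad\Omega_0=(\eta\cdot X)^2\rho_1^{-4}\rho_2^{-3}\nu .
\]
For real $n$, the conditions that $X$ and $w$ are real and $\rho_j>0$ define a $4$-cycle. Its $\Omega$-period is $\mathcal T$. We denote its $\Omega_0$-period by $\mathcal T_0$.

The same equations without $n\cdot X=0$ define a variety, which we compactify to a finite branched cover of $\C\mathbb P^5$. Fix a Whitney stratification in which the added divisor is a union of strata and the unbranched part is a stratum. We need two transversality facts.
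\begin{itemize}
\item For generic null $n$, the hyperplane $n^\perp$ is transversal to all strata.
\item For generic null $n_*\perp U_1$, it is transversal to all strata except above the projective line $\mathsf L$ spanned by $U_1$ and $n_*$.
\end{itemize}
Indeed, suppose that a tangency occurs above a point $X(n)$ depending holomorphically on $n$. Differentiating $n\cdot X(n)=0$ gives $X\cdot dn=0$. In the second case, this means $X\in\mathsf L$. In the first case, it means $X\in\C n$. But the cover is unbranched above a generic null vector, because $\sum\pm q_j(n\cdot U_j)^{-3}\not\equiv0$.

By Thom's first isotopy lemma \cite{GM}, the $\mathcal X_n$ form a locally trivial family over a Zariski open set. Homology classes can thus be transported along paths, and their periods are holomorphic. Fix a generic real $\xi$ and a generic $\xi'$, normalized by $\partial D_1=1$. Let $\mathcal V$ be the group generated by all transports of the real cycle along the line $\xi+\C\xi'$. For $\Gamma\in\mathcal V$, the period $\int_\Gamma\Omega$ solves \eqref{ode}. The same is true on nearby complex lines.

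We use $D=D_1$ as a coordinate on the line. Then
\[
n=n_*+D\eta,\qquad n_*=(0,v),\quad\eta=(1,e),\qquad v\cdot v=e\cdot v=0,\quad e\cdot e=1 .
\]
As the line varies, $\C v$ fills an open subset of the quadric $\{v\cdot v=0\}$. Let $M$ be the monodromy around $D=0$. We fix $C_0=4\pi^2(-2)^{-1/2}$.

\subsection{The two-body period}
For $j\ge2$, let
\[
\varpi_j=S^{-1/2}\big((S-c_j)^2-1\big)^{-3/2}dS .
\]
This is a differential without residues on an elliptic curve. Let $\Lambda\subset\C$ be the $\Z[\frac12]$-module generated by the periods of $\varpi_2$. It contains the finite part of the integral of $\varpi_2$ between any two branch points. It is generated by
\[
\alpha_1=\fp_{c_2+1}^\infty\varpi_2\qquad\text{and}\qquad\alpha_2=\fp_{-\infty}^0\varpi_2 .
\]

\begin{lemma}\label{l2b}
We have $\alpha_1\ne0$. For $\alpha=\alpha_1$ and for $\alpha=2\alpha_2$, there is $\Gamma\in\mathcal V$ such that, as $D\to0$ along a ray,
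\[
\int_{(M-1)^2\Gamma}\Omega_0=\pm4\,C_0\,\alpha\,(\bb_2\cdot v)^{-\frac12}D^{-\frac12}+O(1).
\]
\end{lemma}
\begin{proof}
Write $c=c_2$. For a positive quadratic form with matrix $\mathsf A$ on $\R^5$,
\[
\int_{\mathbb S^4}X_aX_b\,\mathsf A(X)^{-7/2}=\frac{8\pi^2}{15}\,\mathsf A^{-1}_{ab}(\det\mathsf A)^{-1/2}.
\]
Also $\rho_1^{-4}\rho_2^{-3}=\frac{15}4\int_0^\infty\theta^{1/2}(\mathcal R_1+\theta\mathcal R_2)^{-7/2}d\theta$.

On $n^\perp$, write $X=y+\sigma n$, with $y$ in a Euclidean $4$-plane. Then $\mathcal R_j=y\cdot y+(y\cdot U_j-\sigma D_j)^2$. Let $\Xi=D_2U_1-D_1U_2$ and $\Pi=D_1^2+2c\theta D_1D_2+\theta^2D_2^2$. Eliminating $\sigma$ in $\mathsf A=\mathcal R_1+\theta\mathcal R_2$ gives
\[
\det\mathsf A=(1+\theta)^3\Pi,\qquad\mathsf A^{-1}(\eta,\eta)=-\frac{\theta(\eta\cdot\Xi)^2}{(1+\theta)\Pi}.
\]
With $x=D_1/D_2$ and $\theta=x\sigma$, we obtain
\[
\mathcal T_0=-2\pi^2\frac{(\eta\cdot\Xi)^2}{D_2^3}\,x^{-\frac12}\int_0^\infty(1+x\sigma)^{-\frac52}\vartheta,\qquad\vartheta=\frac{\sigma^{3/2}\,d\sigma}{(1+2c\sigma+\sigma^2)^{3/2}} .
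\]
Here $\eta\cdot\Xi=\bb_2\cdot v$ is constant on the line, and $D_2\to-\bb_2\cdot v$ as $D\to0$. Thus, as $x\to0$,
\begin{equation}\label{T0}
\mathcal T_0=\pm2^{-\frac12}C_0(\bb_2\cdot v)^{-\frac12}D^{-\frac12}J+O(1),\qquad J=\int_0^\infty\vartheta .
\end{equation}

Now continue in $x$, which is a M\"obius coordinate on the line. When $b=-1/x$ makes a small turn around $0$, the function $x^{-1/2}\int_0^\infty(1+x\sigma)^{-5/2}\vartheta$ changes by $\pm2x^{-1/2}\fp_0^b(1+x\sigma)^{-5/2}\vartheta$. Take this difference, and send $b$ to $\infty$ along a simple path. We obtain \eqref{T0} with $J$ replaced by twice the integral of $\vartheta$ along that path.

Let $\sigma_*\in(-1,0)$ be the root of $1+2c\sigma+\sigma^2$ closest to $0$. Take two paths along the negative axis that pass on opposite sides of $\sigma_*$ and on the same side of the other root. Adding the results gives \eqref{T0} with $J=4\fp_0^{\sigma_*}\vartheta$.

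In all these cases, $M$ changes the sign of $x^{-1/2}$ and moves the contour only where $|\sigma|\gtrsim|b|$. So $(M-1)^2$ multiplies the leading term by $4$.

Finally, put $S=c+\frac12(\sigma+\sigma^{-1})$ and $\mathsf q=((S-c)^2-1)^{1/2}$. Then $\vartheta=(2S)^{-3/2}(dS+d\mathsf q)$, and $\mathsf q''=-\mathsf q^{-3}$. An integration by parts gives $\vartheta=-2^{-1/2}\varpi_2$ modulo an exact form that contributes nothing to the finite parts. The ray $\sigma>0$ covers $[c+1,\infty)$ twice, and $(\sigma_*,0)$ covers $(-\infty,0)$ once. So the two values of $J$ are $\pm\sqrt2\,\alpha_1$ and $\pm2\sqrt2\,\alpha_2$. The first is the integral of a positive function.
\end{proof}

\subsection{Degeneration of an arbitrary cycle}
On $\mathsf L$, write $X=U_1+an_*$. For $j\ge2$,
\[
\mathcal R_j=(c_j-a\,\bb_j\cdot v)^2-1 .
\]
Its zeros are $a_P=1/(P\cdot v)$, where $P=P_j^\pm=\bb_j/(c_j\pm1)$. These $2(K-1)$ vectors are distinct, so the $a_P$ are distinct for generic $v$.

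Let $\hat\varphi=\sum_{j\ge2}q_j\rho_j^{-3}$. Let $\hat{\mathsf L}$ be the cover of $\mathsf L$ on which $a^{1/2}$, $\rho_2,\dots,\rho_K$ and a cube root $\kappa$ of $q_1$ are defined. It consists of three copies of one curve, one for each $\kappa$.

\begin{lemma}\label{ldeg}
For any integral class $\Gamma$, there is a $1$-chain $\mathfrak c$ on $\hat{\mathsf L}$, with coefficients in $\Z[\frac12]$ and boundary above the points $a_P$, such that as $D\to0$ along a ray,
\begin{align*}
\int_{(M-1)^2\Gamma}\Omega&=\frac{\mathrm{const}}D+\frac73\,C_0D^{-\frac12}\fp_{\mathfrak c}\kappa^4\hat\varphi\,a^{-\frac12}da+O(1),\\
\int_{(M-1)^2\Gamma}\Omega_0&=\frac{\mathrm{const}}D+C_0D^{-\frac12}\fp_{\mathfrak c}\rho_2^{-3}a^{-\frac12}da+O(1).
\end{align*}
These formulas persist on nearby lines, with $\Gamma$ and $\mathfrak c$ transported continuously.
\end{lemma}
\begin{proof}
Choose a null vector $\bar v\perp e$ with $v\cdot\bar v=\frac12$. Write $x=av+a'\bar v+y$, where $y\in\{v,\bar v\}^\perp\simeq\C^3$, and set $t'=t-e\cdot y$. The equation $n\cdot X=0$ reads $a'=2Dt'$. So $[t':a:y]$ are coordinates on the hyperplane, and $\mathsf L=\{y=0\}$ when $D=0$. In the chart $t'=1$,
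\[
\rho_1^2=y\cdot y+2Da,\qquad(\eta\cdot X)^2\nu=\pm i\,da\,d^3y .
\]
We write $\rho=\rho_1$ and $D=\delta^2$, with $\delta>0$.

\textbf{Shape of the cycle.} Let $\mathcal U$ be the part of $\mathcal X_n$ above a thin tube around $\{y=0\}$. By the second transversality fact and the isotopy lemma, the complement of $\mathcal U$ forms a trivial family over a full disc around $D=0$. So $(M-1)\Gamma$ comes from $H_4(\mathcal U)$, on which $M$ also acts.

Take small discs around $a=0$, $a=\infty$ and the points $a_P$, much wider than the tube. Let $\mathcal U'$ be the part of $\mathcal U$ above these discs. Outside $\mathcal U'$, we have $\mathcal R_j\ne0$ for $j\ge2$, and
\[
w=\kappa\rho^{-1}(1+\rho^3\hat\varphi/q_1)^{1/3},\qquad\kappa^3=q_1 .
\]
Thus $\mathcal U\setminus\mathcal U'$ is a bundle over a surface $\mathsf B$, which is an unbranched cover of $\mathsf L$ minus the discs. Its fiber is homotopy equivalent to
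\[
\mathsf F=\{(y,\rho):\rho^2=y\cdot y+2Da,\ \rho\ne0\}.
\]
This is a complex $3$-sphere minus a complex $2$-sphere. The Gysin sequence gives $H_2(\mathsf F)=H_4(\mathsf F)=0$, and an exact sequence
\[
0\to\Z\Theta\to H_3(\mathsf F)\to H_3(\mathbb S^3)\to0,\qquad
\Theta=\big\{|\rho|^2=\tfrac12|Da|,\ y\in(\rho^2-2Da)^{1/2}\,\mathbb S^2\big\}.
\]
The orientation of $\Theta$ depends on a choice of $a^{1/2}$. By the Leray--Serre spectral sequence, $H_4(\mathcal U,\mathcal U')=H_1(\mathsf B,\partial\mathsf B;H_3(\mathsf F))$.

The monodromy acts on the fiber by $(y,\rho)\mapsto(-y,-\rho)$. This is the identity on $H_3(\mathbb S^3)$, so $M-1$ maps $H_3(\mathsf F)$ into $\Z\Theta$. Consequently
\[
(M-1)^2\Gamma=\Theta\times\mathfrak c+(\text{chains in }\mathcal U'),
\]
for a $1$-chain $\mathfrak c$ with boundary above the circles that bound the discs.

Near $a=0$, $(y,\rho)$ are coordinates. Each component of $\mathcal U'$ there is a star-shaped domain minus $\{\rho=0\}$, so it has $H_4=0$. A loop around $a=0$ reverses $\Theta$. Hence the chain in this part of $\mathcal U'$ can be replaced by $\Theta\times(\text{loops})$, with coefficients in $\frac12\Z$. We add these loops to $\mathfrak c$, and do the same at $a=\infty$.

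\textbf{The regular part.} Expand
\[
w^7=\kappa^7\rho^{-7}+\tfrac73\kappa^4\rho^{-4}\hat\varphi+\cdots
\]
in powers of $\rho^3$. On $\Theta$, the odd powers of $\rho$ cancel under $\rho\mapsto-\rho$, and the non-negative even powers integrate to zero. Only $\rho^{-4}$ remains. For holomorphic $g$, a residue computation gives
\begin{equation}\label{res}
\int_\Theta\rho^{-4}g\,d^3y=4\pi\oint\rho^{-3}(\rho^2-2Da)^{\frac12}\bar g\,d\rho=4\pi^2i\,(-2Da)^{-\frac12}\big(g|_{y=0,\,D=0}+O(D)\big),
\end{equation}
where $\bar g$ is the spherical mean of $g$. So $\Theta\times\mathfrak c$ contributes the stated $D^{-1/2}$ terms, up to an overall orientation and an error $O(\delta)$. It remains to show that the chains near the $a_P$ extend $\mathfrak c$ up to these points.

\textbf{Normal form near $a_P$.} Let $P=P_j^\pm$, and fix the branches of $\rho_l$ for $l\ne1,j$. Since $\mathcal R_j$ has a simple zero in $a$, we can use $(y,\rho_j)$ as coordinates. Define $z=\rho_j(1+O(\rho_j^3))$ by $\hat\varphi=q_jz^{-3}$. By the Morse lemma with parameters, after changing $y$ by $O(D)$,
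\[
\rho^2=y\cdot y+D\,m(D,z),\qquad m=2a_P+O(|D|+|z|^2).
\]
Divide $y$, $\rho$ and $z$ by $m^{1/2}$, and multiply $w$ by $m^{1/2}$. We obtain
\begin{equation}\label{nf}
\rho^2=y\cdot y+\delta^2,\quad w^3=q_1\rho^{-3}+q_jz^{-3},\quad\Omega=w^7g\,d^3y\,dz,\quad\Omega_0=\rho^{-4}z^{-3}g_0\,d^3y\,dz .
\end{equation}
Since $a$ is a function of $(D,y,\rho_j^2)$, the holomorphic functions $g$ and $g_0$ have the form
\[
z\,\big(\mathrm{const}+\mathrm{linear}(y)+O(\delta^2+|y|^2+|z|^2)\big).
\]

\textbf{The chains near $a_P$.} Fix a small $\delta_0$. At $\delta=\delta_0$, split the chain in $\mathcal U'$ into three parts. We continue each part to $\delta<\delta_0$.

(a) \emph{Junctions.} These connect $\Theta$, taken in the old coordinates at an endpoint of $\mathfrak c$, to $\Theta\times\{z_0\}$ in the new coordinates. They can be chosen invariant under $\rho\mapsto-\rho$, with $|\rho|\simeq\delta$ and volume $O(\delta^4)$. The even part of the integrand is $O(\delta^{-4})$, so they contribute $O(1)$.

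(b) \emph{Necks.} These are $\Theta\times[z_0,C\delta z_0]$, with $C$ large and fixed. By \eqref{res}, the integral over $\Theta$ is $z^{-2}(\delta^{-1}B(z)+O(\delta))\,dz$, with $B(z)=B(0)+O(z^2)$. Up to the constant factor, $z^{-2}B(z)dz$ is the $1$-form in the statement. So a neck contributes
\[
\mathrm{const}\cdot\delta^{-2}+\delta^{-1}\fp_{z_0}^0z^{-2}B(z)\,dz+O(1).
\]
This extends $\mathfrak c$ to $a_P$.

(c) \emph{The cap.} This is the remaining compact chain, whose boundary is a sum of cycles $\Theta\times\{C\delta z_0\}$. The equations in \eqref{nf} are invariant under the scaling of $(y,\rho,z,\delta,w^{-1})$, and we continue the cap by this scaling. Its period is $k_0\delta^{-2}+k_1\delta^{-1}+O(1)$, where $k_1$ comes from the term linear in $y$. The connected group $SO(3)$ acts on $y$, preserving the equations and the boundary. So the cap is homologous, relative to its boundary, to each of its rotations. Averaging over $SO(3)$ gives $k_1=0$.

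We have built a continuous family of cycles for $0<\delta\le\delta_0$, which therefore represents $(M-1)^2\Gamma$. Summing the contributions gives the two formulas. The whole construction depends continuously on the line.
\end{proof}

\subsection{Reduction modulo \texorpdfstring{$1-e^{2i\pi/3}$}{1-j}}
Let $\mathsf j=e^{2i\pi/3}$. Take $\alpha$ and $\Gamma$ from Lemma \ref{l2b}, and $\mathfrak c$ from Lemma \ref{ldeg}. Let $\mathfrak c_r$ be the part of $\mathfrak c$ on the sheet $\kappa=\mathsf j^rq_1^{1/3}$, for $r=0,1,2$. Set
\[
I_{l,r}(v)=\fp_{\mathfrak c_r}\rho_l^{-3}a^{-\frac12}da\qquad(l\ge2).
\]
By \eqref{ode}, the $\Omega$-period has no $D^{-1/2}$ term. Hence
\begin{equation}\label{two}
\sum_r\mathsf j^r\sum_{l\ge2}q_lI_{l,r}(v)=0,\qquad\sum_rI_{2,r}(v)=\pm4\alpha\,(\bb_2\cdot v)^{-\frac12}.
\end{equation}
By homogeneity, these identities hold on an open subset of the cone $\{v\cdot v=0\}$. They persist under analytic continuation in the complement of the hyperplanes $\{P\cdot v=0\}$ and $\{(P-P')\cdot v=0\}$, where $P\neq P'$ range over the $P_j^\pm$.

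With $S=a\,\bb_l\cdot v$, the integrand of $I_{l,r}$ is $(\bb_l\cdot v)^{-1/2}\varpi_l$. So $I_{l,r}$ is a $\Z[\frac12]$-combination of terms of two kinds.
\begin{itemize}
\item \emph{Constant terms}, of the form $\mathrm{const}\cdot(\bb_l\cdot v)^{-1/2}$. They come from closed paths, and from paths whose endpoints are branch points or points $a_P$ with $P$ parallel to $\bb_l$. For $l=2$, the constant belongs to $\Lambda$, because by \eqref{ord} only $P_2^\pm$ are parallel to $\bb_2$.
\item \emph{Incomplete terms} $\int_0^{a_P}\rho_l^{-3}a^{-1/2}da$, with $P$ not parallel to $\bb_l$.
\end{itemize}
Under continuation along a loop, an incomplete term is multiplied by a sign and a constant term is added to it. The sign is that of the monodromy of $(a_P\mathcal R_l(a_P))^{1/2}$, that is, of the square root of
\[
(P\cdot v)\,\big((P-P_l^+)\cdot v\big)\,\big((P-P_l^-)\cdot v\big).
\]
These three linear forms are pairwise non-proportional, so they define distinct irreducible divisors on the cone. At least one of them is not $\{\bb_2\cdot v=0\}$.

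For each of the above hyperplanes other than $\{\bb_2\cdot v=0\}$, choose a loop that turns once around it and around no other. Let $g_1,\dots,g_m$ be the corresponding continuations, and set $\mathfrak p=\prod_i(1+g_i)$. This operator has three properties.
\begin{itemize}
\item It maps each incomplete term to a constant term with the same $l$, the constant being in $\Lambda$ if $l=2$.
\item It annihilates $(\bb_l\cdot v)^{-1/2}$ for $l\ge3$, by \eqref{ord}.
\item It multiplies $(\bb_2\cdot v)^{-1/2}$ by $2^m$.
\end{itemize}
Thus $\mathfrak p^2I_{l,r}=0$ for $l\ge3$, and $\mathfrak p^2I_{2,r}=\beta_r(\bb_2\cdot v)^{-1/2}$ with $\beta_r\in\Lambda$. Applying $\mathfrak p^2$ to \eqref{two} gives
\[
\beta_0+\mathsf j\beta_1+\mathsf j^2\beta_2=0,\qquad\beta_0+\beta_1+\beta_2=\pm4^{m+1}\alpha .
\]
Subtracting, we find $\alpha\in(1-\mathsf j)\Lambda'$, where $\Lambda'=\Z[\frac12,\mathsf j]\,\Lambda$.

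This holds for the two generators $\alpha_1$ and $2\alpha_2$, so $\Lambda'=(1-\mathsf j)\Lambda'$. But $\Lambda'$ is a non-zero, finitely generated, torsion-free module over the principal ring $\Z[\frac12,\mathsf j]$, hence it is free. The element $1-\mathsf j$ has norm $3$ and is not a unit of this ring. This contradiction proves Proposition \ref{pnv}.\qed

\section{Non-zero dispersion}\label{S5}
\subsection{The exterior region}
Let $\Sigma_A=\{t+|x|\ge A\}$ and $\Sigma_A'=\Sigma_A\setminus\bigcup_k\mathcal C_k$. We claim that, for large $A$,
\begin{equation}\label{ext}
\Big\|u-\sum W_k\Big\|_{L^{7/3}L^{14/3}(\Sigma_A')}\lesssim A^{-\frac52},\qquad\Big\|\sum W_k\Big\|_{L^{7/3}L^{14/3}(\Sigma_A')}\lesssim A^{-\frac32}.
\end{equation}
The second bound follows from $|W_k|\lesssim|X|^{-3}$. By \eqref{far}, $\bW_k-W_k$ has norm $O(A^{-5/2})$ on $\Sigma_A'$. It remains to estimate $\varepsilon$. For $t\ge A/4$, we use \eqref{dec}.

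The set $\Sigma_A\cap\{t\le A/4\}$ is the backward domain of dependence of $\{t=A/4,\ |x|\ge3A/4\}$. By \eqref{pure} and small data theory, the norm of $u$ on this set tends to $0$ as $A\to\infty$. Strichartz estimates for $\Box\varepsilon=\mathcal F$ give, with norms taken on this set,
\[
\|\varepsilon\|\lesssim A^{-\frac52}+\|u\|^{\frac73},\qquad\|u\|\lesssim\|\varepsilon\|+A^{-\frac32}.
\]
This proves \eqref{ext}.

\subsection{Pairing with test waves}
Let $\zeta$ be a test wave, dilated so that it is supported in $\Sigma_1$. Set $\zeta_A=\zeta(\cdot/A)$ and $\boldsymbol\zeta_A=\boldsymbol\zeta(\cdot/A)$. Their $L^\infty L^2$ norms are $O(A^{5/2})$. On the intersection of their support with $\mathcal C_k$, we have $t\simeq A$. The function
\[
I(t)=\int\big(\partial_tu\,\zeta_A-\nabla u\cdot\boldsymbol\zeta_A\big)\,dx
\]
satisfies $I'=\int f(u)\zeta_A\,dx$. By \eqref{pure} and the support of $\zeta_A$, we have $I(t)\to0$ as $t\to+\infty$.

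For $t<0$ and $|x|>|t|+A$, the solution $u$ coincides with a small solution, which scatters. For a free wave of finite energy, the $L^2$ norms of the time derivative and of the gradient on $\{|x|>|t|+A\}$ have the same limit as $t\to-\infty$ \cite[Theorem 2.1]{DKM2}. Therefore
\begin{equation}\label{pair}
\liminf_{t\to-\infty}\|\nabla u(t)\|_{L^2(|x|>|t|+A)}\gtrsim A^{-\frac52}\Big|\int_{\R^6}f(u)\zeta_A\Big| .
\end{equation}

\subsection{Proof of Theorem \ref{th1}(i)}
Take $\zeta$ from Proposition \ref{pnv}. We estimate $\int|f(u)-f(\sum W_k)|\,|\zeta_A|$.

On $\Sigma_A'$, by \eqref{ext}, this integral is $O(A^{-2}A^{-5/2}A^{5/2})=O(A^{-2})$.

On $\mathcal C_k$, we have $|\zeta_A|\lesssim A^{-3}\jp{r_k}^3$. By \eqref{far},
\[
\Big|f(u)-f\Big(\sum W_j\Big)\Big|\lesssim\jp{r_k}^{-4}|\varepsilon|+A^{-1}\jp{r_k}^{-7}+|\varepsilon|^{\frac73}.
\]
By \eqref{dec} and $\|\jp r^{-1}\|_{L^{5/4}(r\lesssim A)}\lesssim A^3$, each of these terms contributes $O(A^{-2})$.

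Finally, $A^3W_k(AX)\to q_k\rho_k^{-3}$ pointwise, and $|A^3W_k(AX)|\lesssim\rho_k^{-3}$. By dominated convergence,
\[
\lim_{A\to\infty}A\int f(u)\zeta_A=\int f(\varphi)\zeta\ne0 .
\]
Together with \eqref{pair}, this proves \eqref{seven}.\qed

\subsection{Proof of Theorem \ref{th1}(ii)}
Take the test wave with $g=h''(s)$, where $h\in C_c^\infty(1,\infty)$ and $\int hs^{-3}\ne0$. With $d_k=\gamma_k(1-\omega\cdot\bl_k)$, we have
\[
\zeta(\tau U_k)=\chi_k''(\tau),\qquad\chi_k(\tau)=\int_{\mathbb S^4}d_k^{-2}h(\tau d_k)\,d\omega,\qquad\int\chi_k\tau^{-3}d\tau=|\mathbb S^4|\int hs^{-3}ds .
\]
The last quantity does not depend on $k$. Let $\tilde\lambda_k(\tau)$ be the scale of $P_k$, and set
\[
m_k=\int V_k\,\partial_\lambda Q_k=\partial_\lambda\int f(Q_k)=\tfrac32\epsilon_k\lambda_k^{1/2}\int W^{7/3}.
\]

Write $f(u)=\mathcal F+\sum f(W_k)+\sum(f(P_k)-f(W_k))$. We have $\int f(W_k)\zeta_A=0$. On the support of $\zeta_A$, the proof of Lemma \ref{lY} gives $|Y_k|\lesssim A^{-2}\jp{r_k}^{-2}$ in $\mathcal C_k$. Together with \eqref{dec} and \eqref{ext}, this yields $\int\mathcal F\zeta_A=O(A^{-1})$. In the last sum, we may replace $\zeta_A$ by $\chi_k''(\tau_k/A)$, again at cost $O(A^{-1})$. Integrating by parts twice in $\tau$, we get
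\begin{equation}\label{first}
\int f(u)\zeta_A=\sum_km_kA^2\int\tilde\lambda_k''(\tau)\chi_k(\tau/A)\,d\tau+O(A^{-1}).
\end{equation}

In $\mathcal C_k$, the function $\psi_k=\varepsilon+Y_k$ satisfies $\Box\psi_k=\mathcal F-\partial_\tau^2P_k$. We test this equation against
\[
\Phi=\chi_k(\tau/A)\,\chi_0(x_k/A)\,\partial_\lambda Q_{k,p_k(\tau)},
\]
where $\chi_0$ is a cut-off with small support, equal to $1$ near $0$. Since $\partial_\lambda Q_p$ lies in the kernel of $-\Delta-f'(Q_p)$,
\[
|(\Box-f'(P_k))\Phi|\lesssim(A^{-2}+|p_k''|)\jp{r_k}^{-3}.
\]
This function has $L^2L^{5/4}$ norm $O(A^{-1/2})$. By \eqref{Y1} and \eqref{dec}, $\psi_k$ has $L^2L^5$ norm $O(A^{-5/2}\log A)$ on the support of $\Phi$. Moreover, on this support,
\begin{gather*}
\mathcal F-f'(P_k)\psi_k=f'(P_k)E_k+O\big(\jp{r_k}^{-1}(\psi_k^2+A^{-6})+|\psi_k|^{\frac73}+A^{-7}\big),\\
E_k=\tau^{-3}\sum_{j\ne k}q_j(c_{jk}^2-1)^{-\frac32}+O(A^{-4}\jp{r_k}).
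\end{gather*}
The function $\partial_\lambda Q_p$ is orthogonal in $L^2$ to $\nabla Q_p$, and its $L^2$ norm $N_0$ does not depend on the soliton. Hence
\[
N_0^2\,A^2\int\tilde\lambda_k''\,\chi_k(\tau/A)\,d\tau=m_k\sum_{j\ne k}q_j(c_{jk}^2-1)^{-\frac32}\int\chi_k\tau^{-3}d\tau+O(A^{-1}\log A).
\]
Since $m_k^2$ is a fixed multiple of $\lambda_k$, \eqref{first} shows that $\int f(u)\zeta_A$ converges to a non-zero multiple of $\Psi$. Together with \eqref{pair}, this proves \eqref{five}.\qed

\end{document}
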